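\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,natbib}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\HC}{\mathsf{HC_l}}
\newcommand{\plant}{\mathsf{plant}}
\newcommand{\del}{\mathsf{del}}
\newcommand{\boot}{\mathsf{boot}}

\begin{document}

\title{The Computational Boundary for Refuting Colorability\\ of a Large Random Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The random graph $G(n,1/2)$ needs on the order of $n/\log n$ colors, but the best
lower bound that efficient algorithms are known to certify is of order $\sqrt n$.
We show that the exponent $1/2$ is the computational boundary, in two senses. Let
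$q\ge n^{1/2+\epsilon}$. First, under the \emph{hidden clique hypothesis}, no
polynomial time algorithm refutes $q$-colorability of $G(n,1/2)$, even with inverse
polynomial probability. The reduction bootstraps a single hidden clique instance,
and uses a Markov chain that covers the graph with cliques while appearing
stationary to efficient tests. It follows that the Krivelevich--Vu approximation of
the chromatic number in expected polynomial time has the optimal exponent, under the
same hypothesis. Second, and unconditionally, no polynomial of degree
$o((\log n/\log\log n)^2)$ refutes $q$-colorability. This proves a conjecture of
Kothari, Vempala, Wein and Xu, whose lower bound required $q\ge n^{2/3+\epsilon}$.
\end{abstract}

\section{Introduction}

With high probability, the chromatic number of $G\sim G(n,1/2)$ is
\begin{align}\label{eq:chi}
\chi(G)=(1+o(1))\,\frac{n}{2\log_2 n}
\end{align}
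\citep{bollobas}. The lower bound in \eqref{eq:chi} is a first moment calculation,
and it proves nothing about a particular sample. The task of finding a proof for the
sample at hand is called \emph{refutation}. It has been studied for random formulas
\citep{feige}, cliques \citep{barak}, constrained principal component analysis
\citep{bkw} and dense subgraphs \citep{bj}, among other problems.

What can be certified quickly often falls far short of what is true. Exhaustive
search certifies \eqref{eq:chi}, while spectral and semidefinite methods stop at
order $\sqrt n$. For the clique number, the analogous barrier is immediate from the
presumed hardness of finding a hidden clique. For the chromatic number it is not.
One hidden independent set supplies a single color class, and a coloring needs
enough classes to cover every vertex. This paper shows that the hardness of one
hidden clique nevertheless determines the boundary for coloring.

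\subsection{Problem Formulation}

Let $\cQ$ denote $G(n,1/2)$, and let $q=q(n)$ be an integer. A \emph{$q$-refuter} is
a randomized algorithm that reads an $n$-vertex graph, answers {\sf NO} or
{\sf MAYBE}, and never answers {\sf NO} on a $q$-colorable graph. Its \emph{success
probability} is the probability that it answers {\sf NO} on $G\sim\cQ$.

\citet{kvwx} introduced a low-degree version of this problem. A polynomial $f$ in
the $\pm1$ edge indicators \emph{weakly separates} $\cQ$ from $q$-colorability if
\begin{align}\label{eq:sep}
f(G)\ge1\ \text{ for every $q$-colorable }G,\qquad
\E_\cQ f=0,\qquad \E_\cQ f^2=O(1).
\end{align}
Answering {\sf NO} when $f(G)<1$ then gives a refuter whose success probability is
bounded away from zero.

In both versions we ask for the largest $q$ that can be refuted. Lower bounds come
from a \emph{quiet planting}: a distribution on $q$-colorable graphs that the tests
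under consideration cannot tell apart from $\cQ$.

\subsection{Prior Work}

Eigenvalue bounds and the Lov\'asz theta function refute $q$-colorability for $q$ up
to order $\sqrt n$ \citep{coja}. \citet{kv} used a spectral certificate to
approximate $\chi(G)$ within a factor $O(\sqrt n/\log n)$ on every graph, in time
that is polynomial on average over $\cQ$. Sum-of-squares lower bounds at
$q=n^{1/2+\epsilon}$ were proved by \citet{km} and, for a stronger formulation, by
\citet{px}. These concern particular convex relaxations. For sparse regular graphs,
a quiet planting was proposed by \citet{bbkmw}.

The closest work is that of \citet{kvwx}. They point out that the natural planted
coloring is detected by its number of edges whenever $q=o(n)$. After the edge
density is corrected, signed triangles still detect it for $q\ll n^{3/4}$. By
planting both cliques and independent sets, they rule out \eqref{eq:sep} in degree
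$o((\log n/\log\log n)^2)$ for $q\ge n^{2/3+\epsilon}$. They conjecture that the
true exponent is $1/2$. We know of no earlier reduction from hidden clique to this
refutation problem for any $q\le n^{1-\Omega(1)}$.

Our reduction resembles a scheme proposed by \citet{clr} for submatrix localization:
draw many resampled copies of one hidden clique instance, average, and clean up the
result to find the clique exactly. They average the resampled matrices, which
creates dependent entries, as \citet{kvwx} observed. We average the \emph{decisions of a test} on the copies, so that
only the law of a single copy matters.

\citet{hs} used random self-reductions to show that many forms of the hidden clique
hypothesis are equivalent. \citet{nr} proved that, under the hypothesis, efficient
tests cannot beat the advantage of low-degree polynomials. They also reweighted the
planted distribution so that it hides one clique with advantage $n^{-C}$. Our
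Lemma~\ref{lem:boot} is a variant of their first result, and its amplification step
is theirs. A reweighting, however, cannot be applied to a given graph, so it does
not directly let one plant a second clique after the first. Our main step is a
planting operation that can be repeated.

\subsection{Notation}

Let $E_n$ be the set of the $N=\binom n2$ pairs in $[n]$. An array
$X\in\{\pm1\}^{E_n}$ is the graph whose edges are its $+1$ entries, so $\cQ$ is the
uniform measure. A graph is $q$-colorable exactly when the vertices of its
complement can be partitioned into at most $q$ cliques. The map $X\mapsto-X$
preserves $\cQ$, running times and degrees. We therefore carry out all constructions
with cliques, and take complements at the end.

A set $F\subseteq E_n$ is viewed as a graph without isolated vertices, with vertex
set $V(F)$ of size $v(F)$. Put $X^F=\prod_{e\in F}X_e$ and
$\hat f(F)=\E_\cQ[f(X)X^F]$. Norms $\|f\|_p$ refer to the uniform measure. A
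\emph{$\theta$-random subset} contains each element independently with probability
$\theta$. We use three operations on arrays:
\begin{itemize}
\item $\plant_SX$ sets all entries with both endpoints in $S$ to $+1$;
\item $\del_eX$ sets the entry $e$ to $-1$;
\item $\boot_UX$ keeps the entries with both endpoints in $U$, and redraws all
others independently and uniformly.
\end{itemize}
Let $\cP_S$ be the law of $\plant_SX$ for $X\sim\cQ$, and let $\cP_\rho$ be its
mixture over a $\rho$-random $S\subseteq[n]$. Since
$\E_{\cP_S}X^F=\mathbf 1\{V(F)\subseteq S\}$, every function $f$ satisfies
\begin{align}\label{eq:fourier}
\E_{\cP_\rho}f=\sum_F\rho^{v(F)}\hat f(F).
\end{align}

A sequence of functions $f:\{\pm1\}^{E_n}\to[0,1]$ is \emph{efficient} if $f(X)$ is
the acceptance probability of a randomized polynomial time algorithm on input $X$.
Algorithms may toss biased coins; simulating these by fair coins changes
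probabilities by at most $2^{-n}$, which we ignore. Throughout, $n$ is sufficiently
large. Implied constants, and the constant $c>0$, may depend on the fixed parameters
and may change between lines.

\subsection{Our Contributions}

The following statement collects Theorem~\ref{thm:quiet} and Lemma~\ref{lem:spec}
of Section~\ref{sec:comp} and Theorem~\ref{thm:ld} of Section~\ref{sec:ld}. Part (i)
is known and is included for comparison.

\begin{theorem}[Computational Boundary for Refutation]\label{thm:main}
Fix $\epsilon\in(0,1/2)$.
\begin{enumerate}
\item[(i)] If $q\le\sqrt n/3$, there is a polynomial time $q$-refuter with success
probability $1-o(1)$.
\item[(ii)] If $q\ge n^{1/2+\epsilon}$, then under the hidden clique hypothesis
$\HC$ every polynomial time $q$-refuter has success probability $n^{-\omega(1)}$.
\item[(iii)] If $q\ge n^{1/2+\epsilon}$, then no polynomial of degree
$o((\log n/\log\log n)^2)$ weakly separates $\cQ$ from $q$-colorability.
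\end{enumerate}
\end{theorem}

Writing $q=n^\alpha$ gives the phase diagram in Table~\ref{tab:phase}. By
\eqref{eq:chi}, refutation without a time limit is possible in all three regions.

\begin{table}[ht]
\centering
\begin{tabular}{l|ccc}
 & $0<\alpha<1/2$ & $1/2<\alpha\le2/3$ & $2/3<\alpha<1$\\ \hline
polynomial time & easy & \textbf{hard under} $\HC$ & \textbf{hard under} $\HC$\\
low degree & easy & \textbf{hard} & hard
\end{tabular}
\caption{Refuting $n^\alpha$-colorability of $G(n,1/2)$. Bold entries are proved
here. For the others, see \citet{kvwx}.}
\label{tab:phase}
\end{table}

Both lower bounds come from explicit quiet plantings. Covering the vertices by
cliques of size close to $\sqrt n$ shifts the counts of many small subgraphs by many
standard deviations. We cancel these shifts by perturbing each edge by a polynomial
in the other edges. The edges are then dependent even given the coloring, unlike in
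the construction of \citet{kvwx}.

\subsection{Organization of the Paper}

Section~\ref{sec:comp} treats polynomial time algorithms: the reduction, the
matching upper bound and the consequence for approximation. Section~\ref{sec:ld}
treats low-degree polynomials. Section~\ref{sec:dis} discusses the scope of the
results, and Section~\ref{sec:pf} contains the proofs.

\section{Computational Boundary}\label{sec:comp}

\subsection{Algorithmic Reduction and Computational Lower Bound}

In the hidden clique model $\mathcal G(n,\kappa)$, one observes $X\sim\cP_S$ for a
uniformly random set $S$ of size $\kappa$. As in \citet{clr}, we assume only that
$S$ cannot be found exactly with probability approaching one.

\paragraph{Hidden Clique Hypothesis for Localization ($\HC$)}
For every fixed $\beta\in(0,1/2)$ and every randomized polynomial time algorithm
$\mathcal A$,
\[
\limsup_{n\to\infty}\ \Prob_{\mathcal G(n,\lfloor n^\beta\rfloor)}
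\big(\mathcal A(X)=S\big)<1 .
\]

\begin{theorem}[Computational Lower Bound by Quiet Planting]\label{thm:quiet}
Fix $\epsilon\in(0,1/2)$ and an integer $C\ge1$. There is a randomized polynomial
time algorithm that outputs an $n$-vertex graph together with a proper coloring
using at most $n^{1/2+\epsilon}$ colors, with the following property. Under $\HC$,
the law $\cP^\star$ of the graph satisfies
\[
|\E_{\cP^\star}f-\E_\cQ f|\le n^{-C}
\]
for every efficient $f$ and all sufficiently large $n$.
\end{theorem}

Fix a rational $\gamma\in(0,1/4)$ and an integer $D\ge3$, and put
$\rho=n^{-1/2-\gamma}$. We would like to plant about $1/\rho$ cliques on
$\rho$-random sets, and compare the graph before and after each planting. But
counting edges detects one planting with advantage of order $n\rho^2$, which is far
more than the $\rho$ per step that such an argument can afford.

The first lemma says that small subgraphs are the only obstacle. It bounds the part
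of \eqref{eq:fourier} that comes from large subgraphs,
\[
\Delta_D(f)=\sum_{F:\,v(F)>D}\rho^{v(F)}\hat f(F).
\]

\begin{lemma}[Bootstrapping and Cleaning Up]\label{lem:boot}
Let $b\ge1$ be an integer and let $D\ge(6b+9)/\gamma$. Under $\HC$, every efficient
$f$ satisfies $|\Delta_D(f)|\le n^{-b}$ for all sufficiently large $n$.
\end{lemma}

It matters that $D$ does not depend on the running time of $f$, because we will
apply the lemma to a test whose running time grows with $D$.

We remove the contribution of small subgraphs by deleting edges. For $e\in E_n$,
define
\begin{align}\label{eq:rate}
r_e(X)=\sum_{F\ni e,\ v(F)\le D}\frac{\rho^{v(F)}}{|F|}\,X^{F\setminus\{e\}},
\end{align}
and let $\bar r_e(X)$ be the point of $[0,2\rho^2]$ nearest to $r_e(X)$. The sum has
$O(n^{D-2})$ terms, so it can be computed in polynomial time.

\medskip
\begin{algorithm}[H]
\KwIn{$n,\gamma,D$. Put $R=\lceil n^{1/2+2\gamma}\rceil$ and $M=2NR$.}
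\KwOut{An array $X\in\{\pm1\}^{E_n}$.}
1. Draw $X\sim\cQ$\;
2. Repeat $M$ times, choosing one of the following moves each time:\\
\quad (a) with probability $1/(2N)$, draw a $\rho$-random set $S$ and replace $X$ by
$\plant_SX$\;
\quad (b) with probability $1/2$, draw $e\in E_n$ and $\omega\in[0,1]$ uniformly,
and replace $X$ by $\del_eX$ if $\omega<\bar r_e(X)$\;
\quad (c) otherwise leave $X$ unchanged.
\caption{Planting and Deletion Chain}\label{alg:chain}
\end{algorithm}
\medskip

Let $\cK f(X)$ be the expected value of $f$ after one move from $X$. The next lemma
is unconditional. It shows that the deletions cancel the small subgraphs, and that
they are too rare to spoil the cover.

\begin{lemma}[Guarantee for the Chain]\label{lem:chain}
\leavevmode
\begin{enumerate}
\item[(a)] Every $f:\{\pm1\}^{E_n}\to[0,1]$ satisfies
$\big|2N\,\E_\cQ[\cK f-f]-\Delta_D(f)\big|\le e^{-n^c}$.
\item[(b)] With probability at least $1-e^{-n^c}$, a partition of the output of
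Algorithm~\ref{alg:chain} into at most $2R$ cliques can be computed in polynomial
time from the algorithm's random choices.
\end{enumerate}
\end{lemma}

\subsection{Spectral Algorithm and Computational Upper Bound}

The standard eigenvalue certificate shows that the exponent in
Theorem~\ref{thm:quiet} cannot be lowered. View the complement $X$ of the input
graph as a symmetric matrix with zero diagonal, and answer {\sf NO} if
$\lambda_{\max}(X)<3\sqrt n-1$.

\begin{lemma}[Guarantee for Spectral Refutation]\label{lem:spec}
For $q\le\sqrt n/3$, this rule is a $q$-refuter with success probability $1-o(1)$.
\end{lemma}

\subsection{Extension to Approximation in Expected Polynomial Time}

An approximation guarantee that holds on every input is a certificate. Consequently
the ratio $O(\sqrt n/\log n)$ of \citet{kv} is optimal up to a factor $n^{o(1)}$.

\begin{corollary}[Lower Bound for Approximation]\label{cor:approx}
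Assume $\HC$ and fix $\epsilon\in(0,1/2)$. No algorithm with polynomial expected
running time under $\cQ$ returns, on every graph $G$, a number $\hat\chi$ with
$\chi(G)\le\hat\chi\le n^{1/2-\epsilon}\chi(G)$.
\end{corollary}

\section{Low-Degree Boundary}\label{sec:ld}

For the unconditional bound we make all corrections at once, so that the moments can
be expanded explicitly. Fix $\epsilon\in(0,1/2)$. In this section and its proofs,
the parameters are
\[
q=\lceil n^{1/2+\epsilon}\rceil,\qquad \rho=1/q,\qquad D=\lceil2/\epsilon\rceil .
\]
Draw independent uniform labels $\sigma_1,\dots,\sigma_n\in[q]$. For $e=\{i,j\}$ and
$A\subseteq E_n$, put
\[
Z_e=\frac{\mathbf 1\{\sigma_i=\sigma_j\}-\rho}{1-\rho},\qquad z(A)=\E\,Z^A .
\]
A graph is \emph{2-connected} if it has at least three vertices, is connected, and
stays connected after the removal of any one vertex. Let $\cH$ be the family of
2-connected $H\subseteq E_n$ with $v(H)\le D$. Draw $Y\sim\cQ$ independently of the
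labels, and define
\begin{align}\label{eq:w}
w_e=\frac{Y_e}{2}-\sum_{H\in\cH,\ H\ni e}\frac{2^{|H|-1}z(H)}{|H|}\,
Y^{H\setminus\{e\}},\qquad \mu_e=Z_e+w_e-Z_ew_e .
\end{align}

\begin{algorithm}[H]
\KwIn{$n,q,D$.}
\KwOut{An array $X\in\{\pm1\}^{E_n}$.}
1. Draw $\sigma$ and $Y$, and compute \eqref{eq:w}\;
2. If $|w_e|\le3/4$ for all $e$, draw the $X_e\in\{\pm1\}$ independently with means
$\mu_e$. Otherwise set all $X_e=+1$.
\caption{Planting with Cancellation of Small Blocks}\label{alg:static}
\end{algorithm}
\medskip

If the endpoints of $e$ have the same label, then $\mu_e=1$. Otherwise
$\mu_e=1-(1-w_e)/(1-\rho)$, which lies in $[-1,1]$ when $|w_e|\le3/4$ and
$\rho\le1/8$. So the algorithm is well defined, and the $q$ label classes are always
cliques of $X$.

\begin{lemma}[Guarantee for the Moments]\label{lem:mom}
There is a constant $C_1=C_1(\epsilon)\ge2$ such that, for every nonempty
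$F\subseteq E_n$, the moment $m(F)=\E\prod_{e\in F}\mu_e$ satisfies
\[
|m(F)|\le(C_1|F|)^{C_1|F|}\,n^{-(1+\epsilon)v(F)/2}.
\]
\end{lemma}

In the natural planted coloring, a connected $F$ has moment $\rho^{v(F)-1}$. The
correction in \eqref{eq:w} gains the missing factor $\rho$ for small $F$. For large
$F$ that factor is not needed.

\begin{theorem}[Low-Degree Lower Bound]\label{thm:ld}
Let $\cP^\circ$ be the law of the complement of the output of
Algorithm~\ref{alg:static}. It is supported on $q$-colorable graphs. There is
$c_0=c_0(\epsilon)>0$ such that, for all sufficiently large $n$, every polynomial
$f$ of degree at most $c_0(\log n/\log\log n)^2$ satisfies
\[
\big(\E_{\cP^\circ}f-\E_\cQ f\big)^2\le n^{-\epsilon/2}\,\mathrm{Var}_\cQ(f).
\]
\end{theorem}

\section{Discussion}\label{sec:dis}

Up to a factor $n^{o(1)}$ in $k$, it is no easier to rule out a partition of
$G(n,1/2)$ into $n/k$ independent sets than to rule out a single independent set of
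size $k$. Both tasks become hard at $k\approx\sqrt n$. Our results leave open the
range between $\sqrt n$ and $n^{1/2+o(1)}$ colors.

\paragraph{Refutation v.s.\ Recovery}
For refutation we may choose the planted distribution, and both constructions use
this freedom. For recovery of the natural planted coloring the distribution is
prescribed. \citet{kvwx} reduce hidden clique to recovery when a fraction of the
vertices is left uncolored. Our argument does not address the fully colored case.

\paragraph{Other Edge Densities}
For $p\le1/2$, keeping each edge with probability $2p$ maps $G(n,1/2)$ to $G(n,p)$
and preserves proper colorings. Hence Theorem~\ref{thm:quiet} holds for every fixed
rational $p\in(0,1/2]$. When $p$ is polynomially small, the spectral bound is of
order $\sqrt{np}$, and this thinning does not match it.

\paragraph{Other Graph Parameters}
Theorem~\ref{thm:quiet} applies to any parameter bounded above by $\chi$, such as
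the fractional chromatic number or the minrank of the complement. Under $\HC$, no
polynomial time algorithm certifies that such a parameter exceeds
$n^{1/2+\epsilon}$ on an inverse polynomial fraction of all graphs.

\section{Proofs}\label{sec:pf}

We first record two standard tools, and then prove the results in the order in which
they are needed.

\subsection{Prerequisite Lemmas}

\begin{lemma}[Hypercontractivity; \citealp{od}, Theorem 9.21]\label{lem:hyper}
If $u$ is a polynomial of degree at most $k$ in independent uniform signs, then
$\|u\|_p\le(p-1)^{k/2}\|u\|_2$ for all $p\ge2$.
\end{lemma}

For fixed $k\ge1$ and $\delta>0$, Markov's inequality with $p=n^{\delta/k}$ gives
\begin{align}\label{eq:tail}
\|u\|_2\le n^{-\delta}t\quad\Longrightarrow\quad
\Prob(|u|>t)\le\exp(-n^{\delta/k}).
\end{align}

The second tool combines Shearer's and Pinsker's inequalities.

\begin{lemma}[Random Marginals]\label{lem:shearer}
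Let $\nu$ be a probability measure on $\{\pm1\}^I$ whose density with respect to the
uniform measure is at most $1/a$. Let $J\subseteq I$ be random, with
$\Prob(e\in J)\le\theta$ for every $e\in I$. Then the marginal $\nu_J$ satisfies
\[
\E_J\,d_{\sf TV}(\nu_J,{\sf unif})\le\sqrt{\tfrac12\theta\log(1/a)} .
\]
\end{lemma}

\begin{proof}
Order $I$ and let $\xi\sim\nu$. With ${\sf H}$ denoting entropy, put
$\delta_e=\log2-{\sf H}(\xi_e\mid\xi_{e'},\,e'<e)\ge0$. By the chain rule,
$\sum_e\delta_e=d_{\sf KL}(\nu\|{\sf unif})\le\log(1/a)$. Conditioning on fewer
coordinates cannot decrease entropy, so
$d_{\sf KL}(\nu_J\|{\sf unif})\le\sum_{e\in J}\delta_e$. The right side has mean at
most $\theta\log(1/a)$. Now apply Pinsker's and Jensen's inequalities.
\end{proof}

\subsection{Main Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:boot}]
Suppose that $|\Delta_D(f)|>n^{-b}$ for infinitely many $n$, and restrict attention
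to these $n$. Put
\[
\theta_0=n^{-\gamma/3},\qquad \rho_1=\rho/\theta_0,\qquad
\kappa=\lfloor n^{1/2-\gamma/3}\rfloor,\qquad a=n^{-2b-1}.
\]
We construct a polynomial time algorithm that finds the clique in
$\mathcal G(n,\kappa)$ with probability $1-o(1)$, contradicting $\HC$.

\medskip\noindent\emph{Step 1: a test with very few false positives.}
Following \citet{nr}, we average $f$ over resampled copies of the input and subtract
the low-order part. With $U$ a $\theta_0$-random subset of $[n]$, let
\[
h(X)=\E\big[f(\boot_UX)\mid X\big]-u(X),\qquad
u(X)=\sum_{v(F)\le D}\theta_0^{v(F)}\hat f(F)X^F .
\]
Since $\E[(\boot_UX)^F\mid X]=\theta_0^{v(F)}X^F$, we have
$h=\sum_{v(F)>D}\theta_0^{v(F)}\hat f(F)X^F$. Parseval's identity and
\eqref{eq:fourier} give
\begin{align}\label{eq:h}
\E_\cQ h^2\le\theta_0^{2D}\le n^{-4b-6},\qquad \E_{\cP_{\rho_1}}h=\Delta_D(f).
\end{align}
The polynomial $u$ has degree at most $D^2$ and $\|u\|_2\le1$. Every monomial of
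$u^2$ involves at most $2D$ vertices. By \eqref{eq:fourier}, Cauchy--Schwarz,
Lemma~\ref{lem:hyper} and $n\rho_1^2\le1$,
\[
\E_{\cP_{\rho_1}}u^2\le\|u\|_4^2\Big(\sum_{v(F)\le2D}\rho_1^{2v(F)}\Big)^{1/2}=O(1).
\]
Hence $\E_{\cP_{\rho_1}}h^2=O(1)$. Cauchy--Schwarz now gives
\[
n^{-b}\le\E_{\cP_{\rho_1}}|h|\le\tfrac12n^{-b}
+O(1)\cdot\cP_{\rho_1}\big(|h|\ge\tfrac12n^{-b}\big)^{1/2}.
\]
Together with \eqref{eq:h} and Markov's inequality, this shows that
\[
\cP_{\rho_1}\big(|h|\ge\tfrac12n^{-b}\big)\ge c\,n^{-2b},\qquad
\cQ\big(|h|\ge\tfrac14n^{-b}\big)\le16\,n^{-2b-6}.
\]

The first term of $h(X)$, and each of the $O(n^D)$ coefficients $\hat f(F)$ in $u$,
is the mean of a variable in $[-1,1]$ that can be sampled in polynomial time. By
Hoeffding's inequality we can therefore estimate $h(X)$ within $n^{-b}/8$, for any
$X$, in polynomial time and with failure probability at most $2^{-n}$. Consider the
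test that permutes the vertices at random, computes this estimate, and accepts if
its absolute value is at least $3n^{-b}/8$. Its acceptance probability $\phi$ is
efficient, is invariant under vertex permutations, and satisfies
\begin{align}\label{eq:phi}
\E_{\cP_{\rho_1}}\phi\ge a,\qquad \E_\cQ\phi\le a\,n^{-4}.
\end{align}
By invariance, $a_s=\E_{\cP_S}\phi$ depends only on $s=|S|$. A $\rho_1$-random set
has more than $2n\rho_1$ elements with probability at most $e^{-n\rho_1/3}\le a/2$.
So there is an integer $s\le2n\rho_1$ with $a_s\ge a/2$. We fix it for the analysis;
the algorithm does not need to know it.

\medskip\noindent\emph{Step 2: the cleaning-up rule.}
We classify each vertex by running the test away from its neighborhood, as in the
search-to-decision reduction of \citet{aakmrx}. Let
\[
\Theta=\{s'/k:\ s',k\in\mathbb Z,\ 0\le s'\le2n\rho_1,\ \kappa/3\le k\le\kappa\}.
\]
Then $|\Theta|\le n$, and every element of $\Theta$ is $O(n^{-\gamma/3})$. Given
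$X\sim\mathcal G(n,\kappa)$, let $V_i=\{j\ne i:X_{ij}=-1\}$. For $i\in[n]$ and
$\theta\in\Theta$ define
\[
\psi_{i,\theta}(X)=\E\big[\phi(\boot_UX)\mid X\big],\qquad
U\text{ a $\theta$-random subset of }V_i .
\]
Estimate all of these numbers within $a/(32n)$ by sampling. This takes polynomial
time and succeeds with probability $1-o(1)$. Output the set of vertices $i$ whose
estimates are below $a/(16n)$ for every $\theta\in\Theta$.

Condition on the hidden clique $S$. The output equals $S$ if the estimates are
accurate and
\begin{align}\label{eq:goal}
\max_{\theta}\psi_{i,\theta}<\frac a{32n}\ \text{ for all }i\in S,\qquad
\max_{\theta}\psi_{i,\theta}\ge\frac a{8n}\ \text{ for all }i\notin S .
\end{align}
If $i\in S$, then $V_i$ is disjoint from $S$, and given $V_i$ the entries inside
$V_i$ are independent and uniform. So $\boot_UX\sim\cQ$, and
$\E\psi_{i,\theta}\le an^{-4}$ by \eqref{eq:phi}. By Markov's inequality and a union
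bound over at most $n^2$ pairs $(i,\theta)$, the first half of \eqref{eq:goal} fails
with probability at most $32/n$.

\medskip\noindent\emph{Step 3: vertices outside the clique.}
This step is a concentration argument in the spirit of \citet{hs}. Fix $i\notin S$.
The number $k=|S\cap V_i|$ is ${\rm Binomial}(\kappa,1/2)$, so $k\ge\kappa/3$ except
with probability $e^{-\kappa/18}$. Condition on such a $V_i$, and take
$\theta=s/k\in\Theta$. The event $\mathcal E=\{|U\cap S|=s\}$ has probability at
least $1/(k+1)\ge1/n$, because $s$ is a mode of ${\rm Binomial}(k,s/k)$.

Let $I$ be the set of pairs that lie inside $V_i$ but not inside $S$. The
restriction $\xi$ of $X$ to $I$ is uniform, and $\psi_{i,\theta}$ is a function of
$\xi$. Let $J_U$ be the set of pairs of $I$ that lie inside $U$. Then
\[
\psi_{i,\theta}(\xi)=\E_U\Phi_U(\xi),\qquad
\Phi_U(\xi)=\E\big[\phi(\boot_UX)\mid U,\xi\big],
\]
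and $\Phi_U$ depends only on the coordinates in $J_U$. Every pair in $I$ has an
endpoint outside $S$. So, conditionally on $U\cap S$, any given pair belongs to
$J_U$ with probability at most $\theta$.

Condition on $U\cap S=S'$, where $|S'|=s$. Under $\cP_{S'}$, the entries not inside
$S'$ are uniform, and $\phi/a_s$ is a probability density on them that is bounded by
$2/a$. Its marginal on $J_U$ has density exactly $\Phi_U/a_s$. A density that is
below $1/2$ on a set of uniform measure $t$ is at total variation distance at least
$t/2$ from uniform. Lemma~\ref{lem:shearer}, averaged over $S'$, therefore gives
\begin{align}\label{eq:unif}
\Prob_{\xi\sim{\sf unif},\,U}\big(\Phi_U(\xi)<a_s/2\ \big|\ \mathcal E\big)
\le\sqrt{2\theta\log(2/a)}=o(1).
\end{align}

Suppose that the set $\mathcal B=\{\xi:\psi_{i,\theta}(\xi)<a/(8n)\}$ has uniform
measure at least $n^{-2}$. Let $\nu$ be the uniform measure on $\mathcal B$, and
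draw $\xi\sim\nu$ independently of $U$. For each $U$, the event in \eqref{eq:unif}
depends only on the coordinates in $J_U$. By Lemma~\ref{lem:shearer} applied to
$\nu$, its conditional probability changes by at most $\sqrt{\theta\log n}=o(1)$,
and so is at most $1/2$. Thus
\[
\E_\nu\psi_{i,\theta}\ge\Prob(\mathcal E)\cdot\frac12\cdot\frac{a_s}2
\ge\frac a{8n},
\]
which contradicts the definition of $\mathcal B$. Hence $\mathcal B$ has measure
less than $n^{-2}$. The second half of \eqref{eq:goal} therefore fails with
probability at most $n(n^{-2}+e^{-\kappa/18})=o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
(a) By the definition of a move,
\begin{align}\label{eq:gen}
2N(\cK f-f)(X)=\big(\E_Sf(\plant_SX)-f(X)\big)
+\sum_e\bar r_e(X)\big(f(\del_eX)-f(X)\big).
\end{align}
By \eqref{eq:fourier}, the first term on the right has $\cQ$-mean
$\sum_{F\ne\emptyset}\rho^{v(F)}\hat f(F)$.

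Consider the second term with $r_e$ in place of $\bar r_e$. Write $f=f_0+X_ef_1$,
where $f_0$ and $f_1$ do not depend on $X_e$. Then $f(\del_eX)-f(X)=-(1+X_e)f_1$.
Since $r_e$ does not depend on $X_e$ either,
\[
\E_\cQ\big[r_e\,(f(\del_eX)-f(X))\big]=-\E_\cQ[r_ef_1]=-\E_\cQ[X_er_ef].
\]
In $\sum_eX_er_e$, each nonempty $F$ with $v(F)\le D$ appears $|F|$ times, each time
as $\rho^{v(F)}X^F/|F|$. Summing over $e$ thus gives
$-\sum_{F\ne\emptyset,\,v(F)\le D}\rho^{v(F)}\hat f(F)$. The two means add up to
$\Delta_D(f)$.

It remains to bound the effect of replacing $\bar r_e$ by $r_e$. The term $F=\{e\}$
in \eqref{eq:rate} equals $\rho^2$. The other terms are distinct monomials, so
\[
\|r_e-\rho^2\|_2^2\le\sum_{v=3}^D2^{D^2}n^{v-2}\rho^{2v}=O(\rho^4n^{-2\gamma}).
\]
By \eqref{eq:tail},
$\cQ(r_e\ne\bar r_e)=\cQ(|r_e-\rho^2|>\rho^2)\le e^{-n^c}$. Also
$|r_e-\bar r_e|\le|r_e|\le n^D$ everywhere. So
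$\sum_e\E_\cQ|r_e-\bar r_e|\le e^{-n^c}$ after decreasing $c$, which proves (a).

\medskip
(b) Call a pair $e$ \emph{marked} if, at any time, a move of type (b) draws $e$
together with $\omega<2\rho^2$. Only marked pairs are ever deleted. The marks do not
depend on the state of the chain. Given the move types and the marks, the planted
sets are independent and $\rho$-random.

The number of planting moves is binomial with mean $R$. The number of moves that
mark a pair containing a given vertex is binomial with mean
$2R(n-1)\rho^2=(2+o(1))\sqrt n$. By Chernoff's bound, except with probability
$e^{-n^c}$, there are between $R/2$ and $2R$ planting moves and every vertex lies in
at most $4\sqrt n$ marked pairs. Condition on move types and marks with these
properties.

Call a planted set \emph{safe for $i$} if it contains $i$ and contains no $j$ such
that $\{i,j\}$ is marked. Each planted set is safe for $i$ with probability at least
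$\rho(1-4\sqrt n\rho)\ge\rho/2$. So the probability that some vertex has no safe set
is at most $n(1-\rho/2)^{R/2}\le n\exp(-n^\gamma/4)$.

Assign each vertex to its first safe set. If $i$ and $j$ are assigned to the same
set, then $X_{ij}$ was set to $+1$ when that set was planted. The pair is unmarked,
so it was never deleted. The assignment is therefore a partition of the final graph
into at most $2R$ cliques.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quiet}]
Choose a rational $\gamma\in(0,\epsilon/2)$, and set $b=C+2$ and
$D=\lceil(6b+9)/\gamma\rceil$. Then $2R\le n^{1/2+\epsilon}\le n$. Run
Algorithm~\ref{alg:chain} and compute the partition in Lemma~\ref{lem:chain}(b).
Output the complement graph, colored by this partition. If no partition into at most
$2R$ cliques is found, output the edgeless graph with one color. This exception has
probability at most $e^{-n^c}$.

Let $X^{(M)}$ be the final state of the chain, and let $f$ be efficient. The
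function $\bar f=M^{-1}\sum_{t=0}^{M-1}\cK^tf$ is also efficient: draw $t$
uniformly, make $t$ moves from the input, and run the test. Telescoping gives
\[
\E f(X^{(M)})-\E_\cQ f=\E_\cQ[\cK^Mf-f]=M\,\E_\cQ[\cK\bar f-\bar f].
\]
Recall that $M=2NR$. By Lemma~\ref{lem:chain}(a) and Lemma~\ref{lem:boot}, the right
side is at most $R(n^{-b}+e^{-n^c})$ in absolute value. Complementation preserves
$\cQ$ and efficiency. The total advantage is thus at most
$n(n^{-C-2}+e^{-n^c})+e^{-n^c}\le n^{-C}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spec}]
If the input is $q$-colorable, then $X$ has a clique of size at least
$n/q\ge3\sqrt n$. Its indicator vector shows that $\lambda_{\max}(X)\ge3\sqrt n-1$.
Under $\cQ$, we have $\lambda_{\max}(X)\le(2+o(1))\sqrt n$ with probability $1-o(1)$
\citep{fk}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
Let the polynomial $t(n)$ bound the expected running time of such an algorithm. Run
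it for $2t(n)$ steps, and answer {\sf NO} if it has returned a value
$\hat\chi>n^{1-\epsilon/2}$. This answer implies $\chi(G)>n^{1/2+\epsilon/2}$. By
Markov's inequality and \eqref{eq:chi}, it is given with probability at least
$1/2-o(1)$ under $\cQ$. This contradicts Theorem~\ref{thm:quiet} with $\epsilon/2$
in place of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mom}]
We begin with two properties of $z$. If $A_1$ and $A_2$ share at most one vertex,
then $z(A_1\cup A_2)=z(A_1)z(A_2)$. Indeed, the two products are independent given
the label of the shared vertex, and by symmetry their conditional means do not
depend on that label. Hence $z(A)$ is the product of $z(B)$ over the \emph{blocks}
$B$ of $A$, that is, over its bridges and maximal 2-connected subgraphs. Since
$\E Z_e=0$, we have $z(A)=0$ if $A$ has a bridge.

Next, $|Z_e|\le1$ and $\E|Z_e|=2\rho$, and the $Z_e$ along a tree are independent.
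Keeping only a spanning tree gives
\begin{align}\label{eq:z}
|z(B)|\le(2\rho)^{v(B)-1}\qquad\text{for connected }B .
\end{align}

\medskip\noindent\emph{Step 1: expansion.}
Expand $\prod_{e\in F}(Z_e+w_e-Z_ew_e)$, and then expand each $w_e$ by \eqref{eq:w}.
A term is described by:
\begin{itemize}
\item the sets $A$ and $W$ of edges that carry a factor $Z_e$ and a factor $w_e$,
respectively, so that $A\cup W=F$;
\item the set $L\subseteq W$ of edges at which a summand other than $Y_e/2$ is
chosen;
\item for each $e\in L$, the chosen graph $H_e\in\cH$, which contains $e$.
\end{itemize}
The monomial in $Y$ of this term is $Y^W\prod_{e\in L}Y^{H_e}$. So the term has mean
zero unless $A$ has no bridge and
\begin{align}\label{eq:parity}
W\text{ is the set of pairs lying in an odd number of the graphs }H_e,\ e\in L .
\end{align}
Call the data a \emph{configuration for $F$} if both conditions hold. Then $m(F)$ is
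the sum, over all configurations, of the weight
\begin{align}\label{eq:weight}
(-1)^{|A\cap W|}\,z(A)\;2^{-|W\setminus L|}
\prod_{e\in L}\Big(-\frac{2^{|H_e|-1}z(H_e)}{|H_e|}\Big).
\end{align}

The \emph{pieces} of a configuration are the blocks of $A$ and the graphs $H_e$,
counted with multiplicity. Each piece is 2-connected and contains an edge of $F$. By
\eqref{eq:parity}, the pieces cover $F$, and
\begin{align}\label{eq:twice}
\text{an edge of a piece that is not in $F$ lies in at least two pieces.}
\end{align}
Call a piece \emph{loose} if at most one of its vertices belongs to other pieces. A
loose piece shares no edge with another piece, so it is contained in $F$ by
\eqref{eq:twice}.

\medskip\noindent\emph{Step 2: small loose pieces cancel.}
Suppose that $B\in\cH$ is a loose piece. Since it shares no edge with the other
pieces, exactly one of the following holds:
\begin{enumerate}
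\item[(I)] $B$ is a block of $A$, and $B\cap W=\emptyset$;
\item[(II)] $B\subseteq W$ and $B\cap A=\emptyset$, and $B\cap L$ is a single edge
$e$, with $H_e=B$.
\end{enumerate}
Removing the edges of $B$ from $A$, $W$ and $L$ leaves a configuration for
$F\setminus B$ whose pieces together meet $V(B)$ in at most one vertex.

Conversely, each such configuration for $F\setminus B$ has one extension of type (I)
and $|B|$ extensions of type (II). By \eqref{eq:weight}, the first multiplies the
weight by $z(B)$, and each of the others multiplies it by $-z(B)/|B|$. So these
$1+|B|$ weights sum to zero.

All these extensions have the same multiset of pieces, and hence the same loose
pieces. Fix an order on $\cH$, and always take $B$ to be the first loose piece that
belongs to $\cH$. This partitions the configurations having such a piece into groups
of total weight zero. From now on we may assume that every loose piece has more than
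$D$ vertices.

\medskip\noindent\emph{Step 3: the remaining weights are small.}
Write $v=v(F)$. Call a vertex of a piece \emph{external} if it is not in $V(F)$, and
let $x$ be the number of external vertices. We claim that
\begin{align}\label{eq:excess}
\sum_{\text{pieces }B}\big(v(B)-1\big)\ \ge\ v\Big(1-\frac1D\Big)+2x .
\end{align}
Let $t_i$ be the number of pieces containing the vertex $i$. Then $t_i\ge1$ on
$V(F)$, and $t_i\ge2$ for external $i$ by \eqref{eq:twice}. Let $n_0$ and $n_1$ be
the numbers of loose and non-loose pieces. Each loose piece has at least $D$
vertices in $V(F)$ that belong to no other piece, so $n_0\le v/D$.

Every non-loose piece $B$ has at least two vertices $i\in V(F)$ with $t_i\ge2$. If
$B$ has no external vertex, this is the definition. Otherwise, consider the vertices
of $V(B)\cap V(F)$ that are adjacent in $B$ to an external vertex. There are at
least two of them. If not, since $|V(B)\cap V(F)|\ge2$, removing at most one vertex
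would disconnect $B$. Each of them is an endpoint of an edge of $B$ outside $F$, and
so has $t_i\ge2$ by \eqref{eq:twice}. It follows that
\[
2n_1\le\sum_{i\in V(F):\,t_i\ge2}t_i\le2\sum_{i\in V(F)}(t_i-1).
\]
Therefore $\sum_Bv(B)=\sum_it_i\ge v+n_1+2x$. Subtracting $n_0+n_1$ proves
\eqref{eq:excess}. By \eqref{eq:z}, \eqref{eq:weight} and \eqref{eq:excess}, the
weight is at most $2^{D^2|F|}(2\rho)^{v(1-1/D)+2x}$ in absolute value.

\medskip\noindent\emph{Step 4: counting.}
There are at most $5^{|F|}$ choices of $(A,W,L)$, and at most $n^x$ choices of the
set of external vertices. Since $v+x\le(D+2)|F|$, each $H_e$ can then be chosen in
at most $2^{D^2}((D+2)|F|)^D$ ways. So, for a constant $C_2$ depending only on $D$,
\[
|m(F)|\le(C_2|F|)^{C_2|F|}\,(2\rho)^{v(1-1/D)}\sum_{x\ge0}(4n\rho^2)^x .
\]
The series is at most $2$, because $n\rho^2\le n^{-2\epsilon}$. Finally,
$2^v\le4^{|F|}$, $\rho\le n^{-1/2-\epsilon}$, and
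$(\frac12+\epsilon)(1-\frac1D)\ge\frac{1+\epsilon}2$ by the choice of $D$. The lemma
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ld}]
Let $d=\lfloor c_0(\log n/\log\log n)^2\rfloor$, and let $X$ be the output of
Algorithm~\ref{alg:static}. Complementation changes only the signs of the moments
$\E X^F$. By Parseval's identity and Cauchy--Schwarz, it suffices to prove
\begin{align}\label{eq:adv}
\sum_{1\le|F|\le d}\big(\E X^F\big)^2\le n^{-\epsilon/2}.
\end{align}

The monomials in the sum in \eqref{eq:w} are distinct. By \eqref{eq:z},
\[
\|w_e-Y_e/2\|_2^2=O\Big(\sum_{v=3}^Dn^{v-2}\rho^{2v-2}\Big)=O(\rho^2).
\]
By \eqref{eq:tail} and a union bound, $\max_e|w_e|>3/4$ has probability at most
$e^{-n^c}$. Since $|\mu_e|\le n^D$ always, we get
$|\E X^F-m(F)|\le(1+n^{Dd})e^{-n^c}$ for $|F|\le d$. There are at most $n^{2d}$ such
$F$, and $d\le\log^2n$. So the sum in \eqref{eq:adv} is at most
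$2\sum_{1\le|F|\le d}m(F)^2+n^{-\omega(1)}$.

The number of $F$ with $v$ vertices and $k$ edges is at most
$n^vv^{2k}\le n^v(2k)^{2k}$. By Lemma~\ref{lem:mom}, for a constant
$C_3=C_3(\epsilon)$,
\[
\sum_{1\le|F|\le d}m(F)^2\le
\sum_{v\ge2}\ \sum_{1\le k\le\min(d,v^2)}(C_3k)^{C_3k}\,n^{-\epsilon v}.
\]
Here $k\le v\sqrt d$ and $\log(C_3k)\le2\log\log n$. So
$(C_3k)^{C_3k}\le n^{2C_3\sqrt{c_0}\,v}$, which equals $n^{\epsilon v/2}$ for
$c_0=(\epsilon/(4C_3))^2$. The double sum is then at most
$d\sum_{v\ge2}n^{-\epsilon v/2}=O(dn^{-\epsilon})$. This proves \eqref{eq:adv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is Lemma~\ref{lem:spec}. For (ii), let $f$ be the probability that the
refuter answers {\sf NO}. Then $\E_{\cP^\star}f=0$, so Theorem~\ref{thm:quiet} gives
$\E_\cQ f\le n^{-C}$ for every fixed $C$ and all large $n$. For (iii), a polynomial
satisfying the first two conditions of \eqref{eq:sep} has
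$\E_{\cP^\circ}f-\E_\cQ f\ge1$. Theorem~\ref{thm:ld} then gives
$\E_\cQ f^2\ge n^{\epsilon/2}$, which violates the third.
\end{proof}

\end{document}
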